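\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Bl}{Bl}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Db}{\mathcal D^b}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Pp}{\mathcal P}
\newcommand{\U}{\mathcal U}
\newcommand{\PP}{\mathbb P}
\newcommand{\Eu}{\mathfrak E}
\newcommand{\Gh}{\widehat\Gamma}

\begin{document}
\title{Semiorthogonal decompositions and Quantum Cohomology of Rational Threefolds and Fourfolds}
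\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dubrovin's conjecture, as refined by Galkin--Golyshev--Iritani and Cotti--Dubrovin--Guzzetti, predicts that a variety has semisimple quantum cohomology exactly when it has a full exceptional collection, and that such a collection gives the monodromy data. We prove the conjecture for all smooth projective rational threefolds. For rational fourfolds we prove that semisimplicity implies the existence of a full exceptional collection with the predicted monodromy data. Both results follow from a theorem which does not assume semisimplicity: the Stokes decomposition of the quantum connection of a rational variety of dimension at most four comes from a semiorthogonal decomposition into derived categories of points, curves and minimal surfaces. In particular, rational threefolds and fourfolds are categorically representable in codimension two. The proof lifts the quantum central charge to Bridgeland stability conditions, and carries the lift along birational maps by an extension theorem of Hartogs type.
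\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dubrovin \cite{Du} conjectured that the quantum cohomology of a Fano variety $X$ is semisimple if and only if $\Db(X)$ has a full exceptional collection. He also predicted that the Stokes and central connection matrices of the quantum connection can be read off from such a collection. This quantitative part was made precise in the $\Gamma$-conjecture II of Galkin, Golyshev and Iritani \cite{GGI} and in Conjecture 5.2 of Cotti, Dubrovin and Guzzetti \cite{CDG}, who proved that the two refinements are equivalent. Following Bayer \cite{Ba04}, we do not assume that $X$ is Fano. Without semisimplicity, one expects a semiorthogonal decomposition of $\Db(X)$ with one component for each eigenvalue of quantum multiplication by the Euler field \cite{KKP,SS,IrICM}.

The quantitative conjecture is known, for example, for projective spaces and Grassmannians \cite{GGI,CDG}, toric Fano varieties \cite{FZ}, quadrics \cite{HK} and del Pezzo surfaces \cite{HKLS}. Parts of the conjecture are known for many Fano threefolds \cite{Ci,Go}. In these cases an exceptional collection is available in advance. In this paper we construct the collection from quantum cohomology, for a class of varieties which has no classification.

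\subsection{Results in the semisimple case}
All varieties are smooth, connected and projective over $\mathbb C$. Semisimplicity means generic semisimplicity of the big quantum product on even cohomology.

\begin{theorem}[cf.\ Section \ref{s:proof}]\label{t:A}
Let $X$ be a rational variety of dimension $n\le4$. Its big quantum cohomology converges. If it is semisimple, then $\Db(X)$ has a full exceptional collection and $\Gamma$-conjecture II holds for $X$.
\end{theorem}

In the conventions of \cite[Theorem 5.19, Corollary 5.8]{CDG}, the conclusion says that there is a full exceptional collection $(E_i)$ whose Gram matrix is inverse to the Stokes matrix, and for which the columns of the central connection matrix are the classes
\[
\frac{i^{\bar n}}{(2\pi)^{n/2}}\,\Gh^-_X\cup e^{-\pi ic_1(X)}\cup\Ch(E_i),\qquad \bar n=n\bmod 2 .
\]
In dimension three we obtain the whole conjecture.

\begin{theorem}[cf.\ Section \ref{s:proof}]\label{t:B}
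For a rational threefold $X$ the following are equivalent: the quantum cohomology is semisimple; $\Db(X)$ has a full exceptional collection; $b_3(X)=0$.
\end{theorem}

\subsection{Results without semisimplicity}
The notation in the next statement is recalled in Section \ref{s:qh}. The form $Z_{\tau,z}$ is the quantum central charge, and $H_u(\tau,\varphi)$ is the space of flat sections attached to an eigenvalue $u$ and a direction $\varphi$.

\begin{theorem}[cf.\ Section \ref{s:proof}]\label{t:main}
Let $X$ have dimension $n\le4$ and be birational to $S\times\PP^k$ with $\dim S\le2$. Then the big quantum cohomology of $X$ converges. On a connected parameter space $\U_X$ which contains the large radius region, the following hold.
\begin{enumerate}
\item The charges $Z_{\tau,z}$, for $\tau\in\U_X$ and $z$ in the universal cover of $0<|z|\le1$, lift to a holomorphic family of Bridgeland stability conditions on $\Db(X)$.
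\item For generic $\tau$ and admissible $\varphi$ there is a semiorthogonal decomposition $\Db(X)=\langle\A_u\rangle_u$, indexed by the eigenvalues, in which $\A_u$ corresponds to $H_u(\tau,\varphi)$ under the $\Gh$-integral structure. These decompositions are all related by mutations.
\item Each $\A_u$ is equivalent to $\Db(X_u)$, where $X_u$ is a point, a curve of positive genus, or a surface with nef canonical class. If $X$ is rational, then $\dim X_u\le\max(n-2,0)$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{c:rep}
Every rational threefold has a semiorthogonal decomposition into derived categories of points and curves. Every rational fourfold has one into derived categories of points, curves and surfaces.
\end{cor}

This answers, in dimensions three and four, the question whether rational varieties are categorically representable in codimension two \cite{BB}; see also \cite{Ku16}.

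We do not prove that a rational fourfold with a full exceptional collection has semisimple quantum cohomology. For this one would have to exclude components such as the derived category of a Barlow surface. Higher dimensions and the remaining irrational varieties are not covered either.

\subsection{The method and its relation to earlier work}
By weak factorization, a rational variety is connected to $(\PP^1)^n$ by blow-ups and blow-downs. Orlov's theorem \cite{Or} carries semiorthogonal decompositions through a blow-up. The difficulty is the blow-down, because the Jordan--H\"older property fails: the orthogonal to an exceptional collection, inside a category with a full one, may contain no exceptional object \cite{Ku13,Kr}. On the quantum side the decomposition is canonical, by Iritani's blow-up theorem \cite{IrBl}. This is the basis of the birational invariants of \cite{KKPY}.

Halpern-Leistner \cite{HL} proposed to obtain canonical decompositions of $\Db(X)$ from paths of stability conditions whose central charges solve the quantum differential equation. Such paths have been found in examples \cite{Zu,Ka,KRZ}. Li's theorem \cite{Li} now provides their starting points at large volume. The problem is to continue them to $z\to0$, since an object may become massless on the way.

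Our main observation is that the constant in the support property obeys a maximum principle. Hence, if the path can be continued for the parameters $\tau$ in one open set, it can be continued for all $\tau$ (Proposition \ref{p:hartogs}). When $Y$ is a blow-up of both $X$ and $X'$, we construct the path near the face of the ample cone of $Y$ which belongs to $X$. We then move it to the face which belongs to $X'$, where it yields a path for $X'$.

The analytic form of the blow-up theorem in Proposition \ref{p:conn} carries out the Riemann--Hilbert construction proposed by Iritani \cite{IrICM}. The computation of asymptotic classes on the extremal ray, with which it starts, is essentially that of Shen and Shoemaker \cite{ShS}.

\subsection{Plan of the paper}
Section \ref{s:qh} fixes the conventions on quantum cohomology. Section \ref{s:stab} proves the maximum principle and a gluing lemma. Section \ref{s:lv} studies stability conditions at large volume. Section \ref{s:good} defines the property which we transport, and shows that it spreads over the whole parameter space. Section \ref{s:bl} shows that it is preserved by blow-ups and blow-downs in codimension two and by products with $\PP^1$. Section \ref{s:proof} deduces the theorems.

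\section{Quantum Cohomology and its Central Charge}\label{s:qh}

\subsection{Notations and preliminaries}
Let $X$ have dimension $n\le4$. Write $H(X)=H^{\rm ev}(X,\mathbb C)$, with Poincar\'e pairing $(\ ,\ )$, and let $H^+(X)$ be its part of positive degree. Homological and numerical equivalence agree on $X$ \cite{Lie}. So $\Ch=\sum_k(2\pi i)^k\operatorname{ch}_k$ embeds the numerical Grothendieck group in $H(X)$.

We say that the quantum cohomology \emph{converges} if the genus zero invariants of degree $d$, with $m$ insertions from a fixed basis, are bounded by $m!\,c^{\,m+A\cdot d}$ for an ample class $A$ and a constant $c$. We then set the Novikov variables equal to $1$, and $\star_\tau$ is holomorphic on its domain of absolute convergence. Its term of degree $d$ is a polynomial of degree $O(A\cdot d)$ in the components of $\tau$ of degree at least $4$. Hence this domain contains $-tA+\tau'$ for $\tau'$ in any bounded set and $\Re t\gg0$. It is stable under subtracting nef classes.

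Let $\Eu$ be the Euler field, and let $\mu=k-n/2$ on $H^{2k}$. The quantum connection is
\[
\nabla_a=\partial_a+z^{-1}a\star_\tau,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\Eu\star_\tau+\mu .
\]
Let $L(\tau,z)$ be its standard fundamental solution, asymptotic to $e^{-\tau/z}$ at large radius. The $\Gh$-integral structure \cite{Ir09,KKP} attaches to $E\in\Db(X)$ the flat section
\[
s(E)=(2\pi)^{-n/2}L(\tau,z)\,z^{-\mu}z^{c_1(X)}\bigl(\Gh_X\Ch(E)\bigr),
\]
where $\Gh_X=\prod\Gamma(1+\delta_j)$ over the Chern roots of $TX$. One has $(s(E)(e^{-\pi i}z),s(F)(z))=\chi(E,F)$. An admissible subcategory $\A$ determines a summand of $H(X)$. We write $s(\A)$ for the space of flat sections obtained by putting the elements of this summand in place of $\Ch(E)$.

For $a\in H(X)$ put $W_a(E)=(a,s(E))$. The \emph{quantum central charge} is $Z=Z_{\tau,z}=W_1$. The forms $W_a$ span the dual of the numerical Grothendieck group, and
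\begin{equation}\label{e:dZ}
\partial_aZ=-z^{-1}W_a,\qquad z\partial_zZ=z^{-1}W_{\Eu}-\tfrac n2Z .
\end{equation}
The monodromy $z\mapsto e^{2\pi i}z$ composes all these forms with the inverse Serre functor.

\subsection{The Stokes decomposition}\label{s:stokes}
Call $\tau$ \emph{generic} if the algebra $(H(X),\star_\tau)$ has the maximal number of characters and these take distinct values $u$ on $\Eu$. Generic points form the complement of a proper analytic subset. There the nilradicals form a vector bundle, and the character $\chi_u$ belonging to $u$ satisfies $\chi_u(a)=\partial_au$; see \cite[Chapters 2--3]{He}.

A direction $\varphi\in\mathbb R$ is \emph{admissible} if the numbers $-\Im(e^{-i\varphi}u)$ are distinct. We order the eigenvalues so that these numbers increase. Let $H_u(\tau,\varphi)$ be the space of flat sections which are bounded by $|e^{-u/z}|e^{o(1/|z|)}$ as $z\to0$ in some sector of opening greater than $\pi$ bisected by $\varphi$. We use the following standard facts about sectorial block decompositions; see \cite[\S8]{HS}, \cite{SS}, \cite{GGI}.
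\begin{itemize}
\item The $H_u$ form a decomposition of the space of flat sections which is semiorthogonal for the pairing above. It is locally constant in $(\tau,\varphi)$.
\item As $z\to0$ in the sector, the values of $H_u$ converge to the generalized $u$-eigenspace of $\Eu\star_\tau$, locally uniformly in $\tau$.
\item Suppose that exactly two of the numbers $\Im(e^{-i\varphi}u)$ cross. Then the sum of the two spaces, the space with the larger $\Re(e^{-i\varphi}u)$, and all the other spaces are unchanged.
\end{itemize}
In the semisimple case $H_u$ is spanned by a section $y_u$ asymptotic to $e^{-u/z}$ times a normalized idempotent. It has self-pairing $1$. The $\Gamma$-conjecture II says that $y_u=\pm s(E_u)$ for a full exceptional collection $(E_u)$. Its validity does not depend on $(\tau,\varphi)$ \cite[\S4.6]{GGI}.

\section{Stability Conditions in Triangulated Categories}\label{s:stab}

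\subsection{Notations and preliminaries}
Our categories are admissible subcategories of derived categories of varieties. Stability conditions are numerical and have the support property. The lattice is the numerical Grothendieck group, except in some auxiliary constructions where it is a quotient of that group.

For a stability condition $\sigma$ with central charge $Z$, let $m=m_\sigma$ be the mass, and let $\phi^\pm$ be the extreme phases. For a linear form $W$ put
\[
\|W\|_\sigma=\sup_{E\text{ semistable}}\frac{|W(E)|}{|Z(E)|}=\sup_{E\ne0}\frac{|W(E)|}{m(E)} .
\]
Let $\dist$ be Bridgeland's metric, the supremum of the differences of $\phi^\pm(E)$ and of $\log m(E)$. Then $\|W\|_{\sigma'}\le e^{\dist(\sigma,\sigma')}\|W\|_\sigma$. For $c\in\mathbb C^*$ with a chosen logarithm, $c\sigma$ has charge $cZ$ and phases shifted by $\arg c/\pi$. We use the following facts from \cite{Br}, \cite[Appendix A]{BMS}, \cite{Ba19} and \cite{Ik}.
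\begin{itemize}
\item[(B1)] A smooth path $Z_r$ of charges has a unique continuous lift $\sigma_r$ with given initial point. The lift exists as long as the \emph{speed} $\|\dot Z_r\|_{\sigma_r}$ stays bounded, and its length is at most the integral of the speed. In particular, if $\|Z'-Z\|_\sigma$ is small, then $Z'$ is the charge of a nearby $\sigma'$, which we call a \emph{small deformation} of $\sigma$.
\item[(B2)] Two stability conditions with the same charge are equal if their phases differ by at most a constant smaller than $1$.
\item[(B3)] Let a quadratic form be nonnegative on $\sigma_0$-semistable objects and negative definite on every $\ker Z_r$. Then the path lifts, and the form is nonnegative on all $\sigma_r$-semistable objects.
\item[(B4)] Stability of an object is an open condition. Over a compact set of stability conditions, the semistable objects of bounded mass have finitely many classes. Mass is subadditive in exact triangles.
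\end{itemize}

\subsection{A maximum principle}

\begin{prop}\label{p:max}
Let $\sigma_p$ and $W_p$ be holomorphic families of stability conditions and of linear forms over a closed disc or annulus. On an annulus we allow both to be multivalued, with monodromy given by the same autoequivalence. Then $\|W_p\|_{\sigma_p}$ attains its maximum on the boundary. Consequently $\log\|W_p\|_{\sigma_p}$ is subharmonic.
\end{prop}

\begin{proof}
We may assume that $W$ is not identically zero. Fix $\varepsilon>0$, and for $\sigma_p$-semistable $E$ put
\[
f(p,E)=|W_p(E)|\,|Z_p(E)|^{-1-\varepsilon}.
\]
Let $p$ range over a compact fundamental domain. Since $f=O(|Z_p(E)|^{-\varepsilon})$, only finitely many classes give values near $\sup f$. Take a maximizing sequence $(p_k,E_k)$ with $p_k\to p$ and with $E_k$ of fixed class. The $\sigma_p$-Harder--Narasimhan factors of the $E_k$ have finitely many classes, and the spread of their phases tends to $0$. So $E_k$ is $\sigma_p$-semistable for large $k$. Thus the supremum is attained, on a closed set of points $p$.

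A maximizing $E$ is stable. Otherwise its Jordan--H\"older factors $E_i$ would give
\[
|W_p(E)|\le\sup f\cdot\sum_i|Z_p(E_i)|^{1+\varepsilon}<\sup f\cdot|Z_p(E)|^{1+\varepsilon}.
\]
Hence $E$ is stable near $p$. If $p$ is an interior point, the harmonic function $\log f(\cdot,E)$ has a local maximum there and is locally constant. So the set where the supremum is attained is also open in the interior, and it meets the boundary. Masses are bounded below on the boundary, and letting $\varepsilon\to0$ gives the first assertion. For the second, apply the first to $e^{g(p)}W_p$ with $g$ holomorphic.
\end{proof}

\subsection{Approximate slicings}
A \emph{filtration} $\Pp$ is a family of bounded t-structures $(\Pp(>\phi),\Pp(\le\phi))$, $\phi\in\mathbb R$, with $\Pp(>\phi)$ decreasing in $\phi$ and $\Pp(>\phi+1)=\Pp(>\phi)[1]$. Write $\Pp(\phi,\psi]=\Pp(>\phi)\cap\Pp(\le\psi)$. Every stability condition gives a filtration.

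A functor is \emph{$\varepsilon$-exact} if it maps each $\Pp(\phi,\psi]$ into $\Pp'(\phi-\varepsilon,\psi+\varepsilon]$. It is \emph{exact} if one can take $\varepsilon=0$. Two filtrations are \emph{$\varepsilon$-close} if the identity is $\varepsilon$-exact.

Suppose that $\Phi$ is $\varepsilon$-exact with $\varepsilon<1/2$ and kills no nonzero object. Then $\Phi E\in\Pp'(\phi,\psi]$ implies $E\in\Pp(\phi-\varepsilon,\psi+\varepsilon]$, as one sees by applying $\Phi$ to the truncation triangles of $E$. Thus two filtrations for which such a functor is $\varepsilon$-exact are $2\varepsilon$-close.

\begin{lemma}\label{l:improve}
Let $\eta<\delta<1/2$. Suppose that, for all short intervals $(\phi,\psi]$, every nonzero $E\in\Pp(\phi,\psi]$ has $Z(E)\ne0$ with phase in $[\phi-\eta,\psi+\eta]$. If $\sigma$ has charge $Z$ and is $\delta$-close to $\Pp$, then it is $\eta'$-close to $\Pp$ for every $\eta'>\eta$.
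\end{lemma}

\begin{proof}
Let $\eta<\eta'<\delta$, and let $E$ be $\sigma$-semistable of phase $\phi$. Let $E'\to E\to E''$ be its $\Pp$-truncation at $\phi+\eta'$. If $E'\ne0$, cutting $E'$ into thin pieces shows that $Z(E')$ has phase in $(\phi,\phi+1)$. On the other hand the $\sigma$-phases of $E'$ exceed $\phi-1$. They are at most $\phi$, since $E'$ is an extension of $E$ by $E''[-1]$. This is a contradiction. The lower bound is dual.
\end{proof}

\subsection{Gluing}\label{s:glue}
Let $\D=\langle\A,\B\rangle$, with decomposition triangles $E_\B\to E\to E_\A$. The \emph{gluing functors} $M\colon\B\to\A$ and $M'\colon\A\to\B$ are defined by
\[
\Hom(A,B[1])=\Hom(A,MB)=\Hom(M'A,B).
\]
Let $\sigma_\A,\sigma_\B$ be stability conditions for which $M$ and $M'$ shift phases by bounded amounts. Put
\[
Z(E)=Z_\A(E_\A)+Z_\B(E_\B),\qquad |E|=m(E_\A)+m(E_\B).
\]
Let $i^!$ be right adjoint to the inclusion of $\A$. Gluing t-structures \cite{BBD} gives a filtration $\Pp^\A$. An object $E$ lies in $\Pp^\A(>\phi)$ if $E_\A$ and $E_\B$ have phases $>\phi$. It lies in $\Pp^\A(\le\phi)$ if $i^!E$ and $E_\B$ have phases $\le\phi$. Taking $\B$ as the subcategory gives, dually, a filtration $\Pp^\B$.

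A stability condition \emph{splits} along a semiorthogonal decomposition if every semistable object is a direct sum of objects of the components. It then restricts to each component. The \emph{gap} $g$ of $(\sigma_\A,\sigma_\B)$ is the infimum of $\phi(B)-\phi(A)$ over semistable $A\in\A$, $B\in\B$ with $\Hom(A,B)\ne0$.

If $g\ge2$, then $\Pp^\A=\Pp^\B$ is the slicing of a split stability condition with charge $Z$, as in \cite{CP}. Every stability condition at distance less than $(g-1)/2$ from it also splits. Indeed, the two components of a semistable object then have phases in an interval of length less than $g-1$, so the morphism $E_\A\to E_\B[1]$ vanishes.

We need to glue also when there is no gap but one component is very light, a situation close to that of \cite{BPPW}. Fix a sufficiently small absolute constant $\eta>0$ and consider three conditions.
\begin{itemize}
\item[(a)] $\Hom(A,B[1])=0$ for semistable $A,B$ with $\phi(A)>\phi(B)+\eta$.
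\item[(b)] $m(MB)\le\eta\,m(B)$ for all $B\in\B$.
\item[(c)] $m(M'A)\le\eta\,m(A)$ for all $A\in\A$.
\end{itemize}
We call $\sigma$ \emph{glued} from $(\sigma_\A,\sigma_\B)$ if it has charge $Z$ and one of the following holds: $\sigma$ is $\frac1{10}$-close to $\Pp^\A$ and (a) or (b) is satisfied; or $\sigma$ is $\frac1{10}$-close to $\Pp^\B$ and (a) or (c) is satisfied.

\begin{lemma}\label{l:glue}
\begin{enumerate}
\item A glued $\sigma$ is $O(\eta)$-close to the filtration in question, and $|E|\le2|Z(E)|$ for $\sigma$-semistable $E$.
\item For every linear form $W$, the numbers $\|W\|_\sigma$ and $\max(\|W|_\A\|_{\sigma_\A},\|W|_\B\|_{\sigma_\B})$ agree up to an absolute factor.
\item Consider a path of pairs $(\sigma_\A,\sigma_\B)$ along which (a) or (b) always holds, or along which (a) or (c) always holds. A stability condition glued in the corresponding way at the initial point continues along the path, and stays glued.
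\end{enumerate}
\end{lemma}

\begin{proof}
By duality we treat only $\Pp=\Pp^\A$. Let $E\in\Pp(\phi,\psi]$ with $\psi-\phi\le1/4$. We claim that $Z(E)$ is, up to an error $O(\eta)|E|$, a sum of vectors of total length $|E|$ with phases in $[\phi,\psi]$. The only part of $E$ which needs attention is the part $A'$ of $E_\A$ with phases $>\psi$. Consider the triangle
\[
i^!E\to E_\A\to ME_\B .
\]
In case (a) it shows that $A'$ has phases $\le\psi+\eta$, which proves the claim.

In case (b), take cohomology for the heart of $\sigma_\A$ with phases in $(\psi,\psi+1]$, and rotate so that $\psi=0$. The map $H^k(E_\A)\to H^k(ME_\B)$ is an isomorphism for $k<0$ and injective for $k=0$. Put $m_0=m(ME_\B)\le\eta|E|$. Every subobject of $H^0(ME_\B)$ has $\Im Z\le m_0$ and $\Re Z\ge-m_0$. Apply this to $H^0(E_\A)$ and to its part of phase $>1/2$. We get $|Z(H^0(E_\A))-m(H^0(E_\A))|\le4m_0$. Hence $Z(A')=m(A')+O(m_0)$, and the claim follows.

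The claim and Lemma \ref{l:improve} give (1). Part (1) bounds $\|W\|_\sigma$ by twice the maximum in (2).

For the converse, note that an object $E$ of a thin slice of $\Pp$ has $m_\sigma(E)\le2|Z(E)|$, so that $|W(E)|\le2\|W\|_\sigma|Z(E)|$. This applies to the semistable objects of $\A$. Now let $B\in\B$ be semistable of phase $\phi$, and truncate it at $\phi$ with respect to $\Pp$. The upper part is the part of $i^!B=MB[-1]$ with phases $>\phi$. It vanishes in case (a), and it is an object of $\A$ of mass $\le\eta\,m(B)$ in case (b). The lower part lies in a thin slice. So $|W(B)|\le3\|W\|_\sigma|Z(B)|$, which proves (2).

For (3), part (2) bounds the speed while $\sigma$ is glued. The filtration moves no further than $\sigma_\A$ and $\sigma_\B$ do. Part (1) restores the closeness after each small step.
\end{proof}

\section{Stability Conditions at Large Volume}\label{s:lv}

This section rests on the construction of Li \cite{Li}. Related results on the support property and on changing the polarization are in \cite{GRRZ,Ch}. We need them in an asymptotic form. When we compare stability conditions on different varieties, we rescale so that points have charge $1$ and phase $0$.

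We use Polishchuk's criterion \cite[Corollary 2.2.2]{Po}. Let $V'\subset V$ be a closed embedding such that $\Oo_{V'}\otimes-$ does not lower phases. Then a stability condition on $V$ \emph{restricts} to one on $V'$ for which push-forward is exact.

\subsection{Products with an elliptic curve}
Fix an elliptic curve $C$ and a point $x\in C$.

\begin{lemma}\label{l:ell}
Let $\sigma$ be a stability condition on $V\times C$.
\begin{enumerate}
\item If $F$ is semistable of phase $\phi$, then $F\otimes\Oo_{V\times x}$ has phases in $[\phi,\phi+1]$. Hence $F(-V\times x)$ has phases $\le\phi$.
\item For a line bundle $L$ on $C$, the functor $-\boxtimes L$ is exact for a stability condition on $V$ which depends continuously on $\sigma$.
\item If the charge $Z_t$ of $\sigma$ is the product of a form on $V$ and $\int_Ce^{t[x]}\Ch$, with $\Re t>0$, then $\|\partial_tZ_t\|_\sigma\le1/\Re t$.
\end{enumerate}
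\end{lemma}

\begin{proof}
For (1) we follow \cite[Lemma 2.3]{Li}. The condition $\sigma$ is invariant under $\operatorname{Pic}^0(C)$. Therefore the Harder--Narasimhan factors of $F\otimes\Oo_{V\times x}$ are supported on $V\times x$, and twisting by $\Oo(V\times x)$ fixes them. Use the triangle $F(-V\times x)\to F\to F\otimes\Oo_{V\times x}$. It shows that the first factor has a nonzero map to $F$ or $F[1]$, and that the last factor receives a nonzero map from $F$ or $F[1]$. This proves (1).

By (1), $\sigma$ restricts to $V\times x$. An autoequivalence of $\Db(C)$ takes $\Oo_x$ to $L$, which gives (2).

For semistable $F$ we have $\partial_tZ_t(F)/Z_t(F)=1/(t-t_*)$, where $t_*\in\mathbb C\cup\{\infty\}$ is the zero of the affine function $t'\mapsto Z_{t'}(F)$. Since $Z_t(F\otimes\Oo_{V\times x})=2\pi i\,\partial_tZ_t(F)$, part (1) says that $t_*$ is outside the horodisc $\Re t'>\Re t$. The autoequivalences of $\Db(C)$ act on $t/2\pi i$ through $SL_2(\mathbb Z)$. So $t_*$ is outside every open horodisc which has $t$ on its boundary and is based at a rational point. These horodiscs cover the right half-plane minus $t$. Hence $|t-t_*|\ge\Re t$.
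\end{proof}

On $C^N$, with fibre classes $h_j$, there is a stability condition with charge $\int e^{\sum t_jh_j}\Ch$ for $t_j=2\pi$. Moreover a stability condition on $C^N$ is determined by its charge and the phase of points. See \cite{Liu}, \cite[Theorems 1.1, 4.5]{LMPSZ}. By Lemma \ref{l:ell}(3) and (B1), such stability conditions exist for all $\Re t_j>0$ and form a continuous family.

Let $g\colon C^r\to\PP^r$ be the quotient by $(\mathbb Z/2)^r\rtimes\mathfrak S_r$. Li shows that $g^*g_*F$ is an iterated extension of objects $w^*F\otimes L_w^{-1}$, where $w$ is in this group and $L_w$ is a product of effective line bundles from the factors \cite[\S\S4, 6]{Li}. The same then holds for a product of such maps.

Suppose that $t_j$ is constant on each block of factors. By uniqueness the stability condition is invariant under the group. By Lemma \ref{l:ell}(1), $g^*g_*$ does not raise phases. So the stability condition descends to the product of projective spaces, with $g^*$ exact \cite[Proposition 3.4]{Li}. We may also leave one block $C^r$ undescended. We write $h=g^*\Oo(1)$.

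\subsection{Large volume families}
A \emph{frame} on $X$ is a list $A=(A_1,\dots,A_k)$ of globally generated line bundles, at least one of which is very ample. Write $tA=\sum t_iA_i$.

\begin{prop}\label{p:lv}
Let $\dim X\le4$. Fix a frame and a bounded set of classes $\gamma\in1+H^+(X)$. For $\Re t_i\ge T\gg0$ there is a continuous family $\sigma_{t,\gamma}$ with charges $\int_X\gamma\,e^{tA}\Ch$. The following hold uniformly as $T\to\infty$.
\begin{enumerate}
\item Tensoring with a fixed vector bundle is $o(1)$-exact. Tensoring with a fixed object multiplies masses by at most a constant.
\item For $a\in H^+(X)$, the form $\int_Xa\,e^{tA}\Ch$ has norm $o(1)$.
\item Push-forward from a fixed smooth subvariety, with the restricted frame, is $o(1)$-exact.
\end{enumerate}
\end{prop}

\begin{proof}
The frame embeds $X$ in a product of projective spaces. There, tensoring with a fixed line bundle translates $t$ by a constant. By Lemma \ref{l:ell}(3) it moves the stability condition by $O(1/T)$. The sheaf $\Oo_X$ has a finite resolution by sums of line bundles which starts with $\Oo$. So the stability condition restricts to $X$. Its charge $Z$ has the required form for one algebraic class $\gamma_0$, and it satisfies (3).

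Let $A_1$ be very ample. A coherent sheaf is a direct summand of a finite complex, in degrees $\le0$, of sums of powers of $A_1$: truncate a resolution beyond length $\dim X$. So tensoring with the sheaf lowers phases by at most $o(1)$, and multiplies masses by at most a constant. For a vector bundle, apply this also to its dual and use adjunction. This proves (1).

In particular the forms $Z(-\otimes y)$, $y\in K_0(X)$, have bounded norm. They span the dual of the numerical Grothendieck group, so the support property holds for that group.

Now let $\lambda$ be any limit of functionals $y\mapsto Z(E\otimes y)/Z(E)$, with $E$ semistable and $T\to\infty$. Then $\lambda(\Oo)=1$ and $\lambda(y\otimes A_1)=\lambda(y)$. By (1), $\lambda$ is real and nonnegative on vector bundles. Write a class $y$ of rank zero as a vector bundle minus a sum of powers of $A_1$. Twist the bundle until it is globally generated, and divide by a general trivial subbundle to obtain a bundle $V$ of rank at most $\dim X$. Then $\lambda(y)=\lambda(V)-\operatorname{rk}V\ge-\dim X$. This holds for all integer multiples of $y$, so $\lambda(y)=0$.

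This proves (2) for algebraic $a$. Any $a\in H^+(X)$ defines the same form as its orthogonal projection to the algebraic classes. Finally, (2) allows us to change $\gamma_0$ to $\gamma$ by a small deformation, which preserves (1)--(3).
\end{proof}

We call the $\sigma_{t,\gamma}$ and their scalar multiples \emph{large volume} stability conditions. By (1) and (B2), their family is preserved by tensoring with line bundles.

Leaving a block $C^r$ undescended gives stability conditions $\sigma_{t,\gamma}\boxtimes\sigma_b$ on $X\times C^r$, with charges $\int\gamma\,e^{tA+bh}\Ch$. They satisfy (1)--(3) for objects, classes and subvarieties coming from $X$, uniformly in $b>0$.

By Lemma \ref{l:ell}(2) and uniqueness on $C^N$, the functor $-\boxtimes\Oo(kh)$ from $\sigma_{t,\gamma}$ to $\sigma_{t,\gamma}\boxtimes\sigma_b$ is exact up to the shift of phases
\[
\phi_k=r\Bigl(\frac1\pi\arg(b+2\pi ik)-\frac12\Bigr).
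\]
Note that $\phi_k\to0$ as $k\to+\infty$ and $\phi_k\to-r$ as $k\to-\infty$.

\subsection{Changing the frame}
Let $f\colon V\to\PP^r$ be a morphism in general position with respect to $g$. Put $\widetilde V=V\times_{\PP^r}C^r\subset V\times C^r$. Let $\Phi\colon\Db(V)\to\Db(V\times C^r)$ be pull-back to $\widetilde V$ followed by push-forward. It kills no nonzero object.

\begin{lemma}\label{l:graph}
Fix $b$. Consider a sequence of pairs of stability conditions on $V$ and $V\times C^r$. Suppose that every $-\boxtimes\Oo(kh)$ is exact up to the shift $\phi_k$, and that tensoring with any fixed vector bundle on $V$ is $o(1)$-exact. Then $\Phi$ is $o(1)$-exact.
\end{lemma}

\begin{proof}
Pull back Beilinson's resolution of the diagonal. For every $k$ it shows that $\Phi E$ is an iterated extension of the objects
\[
\bigl(E\otimes f^*\Omega^j(j-k)\bigr)\boxtimes\Oo((k-j)h)[j],\qquad 0\le j\le r .
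\]
If $E$ is semistable of phase $\phi$, these have phases $\phi+\phi_{k-j}+j+o(1)$. Taking $k\gg0$ gives the lower bound, and taking $k\ll0$ gives the upper bound.
\end{proof}

\begin{cor}\label{c:frames}
Let $H$ be globally generated, and fix $b\gg0$. If all $\Re t_i$ are large enough, then $\sigma_{t,\gamma e^{bH}}$ for the frame $A$ equals $\sigma_{(t,b),\gamma}$ for the frame $(A,H)$. So the large volume stability conditions for all frames form one connected family.

For any stability condition in the connected component of this family, every Fourier--Mukai endofunctor shifts phases by a bounded amount and multiplies masses by at most a constant.
\end{cor}

\begin{proof}
Let $f$ be given by $H$. The functor $\Phi$ is nearly exact for the second stability condition by construction, and for the first by Lemma \ref{l:graph}. Now apply (B2). Any two frames are related by adding and removing members.

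A Fourier--Mukai functor is a summand of a finite extension of functors $\Hom^\bullet(G,-)\otimes G'$. These shift phases by a bounded amount, by Serre duality. They are bounded on masses because $\dim\Hom^\bullet(G,E)=O(m(E))$. This bound holds for Li's stability conditions \cite[Theorem 1.3]{LLL}, hence at any finite distance from them.
\end{proof}

\section{Continuation of Quantum Stability Conditions}\label{s:good}

\subsection{Good varieties}
Suppose that $\dim X\le4$ and that the quantum cohomology of $X$ converges. Consider the pairs $(\tau,\sigma)$, with $\tau$ in the domain of convergence, such that $\sigma$ has charge $Z_{\tau,1}$ and continues around $|z|=1$ to its image under the Serre functor. They form a complex manifold, \'etale over $H(X)$.

Let $\tau=-tA+\tau'$, with $\tau'$ bounded and $\Re t_i\gg0$. For $\log z$ in a compact set, $Z_{\tau,z}$ is a scalar multiple of $\int\gamma\,e^{tA}\Ch$ with $\gamma$ bounded. So the large volume stability conditions give such pairs. By Corollary \ref{c:frames} they lie in one connected component, which we denote by $\U_X$. We write its points simply as $\tau$, and we write $\sigma(\tau,z)$ for the continuation in $z$.

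\begin{defi}
The variety $X$ is \emph{good} if its quantum cohomology converges and the following hold on some nonempty open set of generic points of $\U_X$.
\begin{itemize}
\item[(G1)] $\sigma(\tau,z)$ continues to $0<|z|\le1$, and the norms $\|W_a\|$ are bounded in $z$, locally uniformly in $\tau$.
\item[(G2)] $\|W_a\|\to0$ as $z\to0$, for $a$ in the nilradical of $\star_\tau$.
\item[(G3)] For some $\tau$ in this set and some admissible $\varphi$, there is a semiorthogonal decomposition $\Db(X)=\langle\A_u\rangle$ with $s(\A_u)=H_u(\tau,\varphi)$. The condition $\sigma(\tau,z)$ splits along it for $\arg z=\varphi$ and $|z|$ small.
\end{itemize}
We call the categories $\A_u$ the \emph{components} of $X$.
\end{defi}

\begin{lemma}\label{l:nef}
If $\dim X\le2$ and $K_X$ is nef, then $X$ is good, with the single component $\Db(X)$.
\end{lemma}

\begin{proof}
The genus zero invariants of nonzero degree vanish for dimension reasons, so $L=e^{-\tau/z}$. Let $\tau_k$ be the part of $\tau$ in $H^{2k}$. For $a\in H^{2k}$,
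\[
W_a=(2\pi z)^{-n/2}e^{-\tau_0/z}\,z^k\int_Xa\,\Gh_X\,e^{-z\tau_2}\,e^{-\tau_1+K_X\log(1/z)}\Ch .
\]
A multiple of $K_X$ is globally generated. Include it in the frame. Then the whole path $0<|z|\le1$ stays at large volume, and Proposition \ref{p:lv} gives (G1) and (G2). There is only one eigenvalue, so (G3) is trivial.
\end{proof}

\subsection{The extension theorem}

\begin{prop}\label{p:hartogs}
If {\rm(G1)} holds on a nonempty open subset of $\U_X$, then it holds on all of $\U_X$. Moreover, for fixed $\tau$, the norm $\|W_a\|_{\sigma(\tau,z)}$ is bounded by its maximum on $|z|=1$.
\end{prop}

\begin{proof}
Since $\U_X$ is connected, it suffices to prove the following. If (G1) holds near the centre of a closed coordinate ball, then it holds in the interior of the ball.

Choose a small closed concentric ball on which (G1) holds, and let $a$ run over a basis of $H(X)$. Let $c_0$ bound the norms $\|W_a\|$ over the large ball for $|z|=1$, and over the small ball for all $z$. Restrict to a complex line through the centre, with a coordinate $p$ in which the balls are $|p|\le1$ and $|p|\le\rho_0$. Fix an integer $k\ge1$. For $\rho\in[\rho_0,1]$ put
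\[
R_\rho=\bigl\{\rho_0\le|p|\le\rho,\ \ (|p|/\rho)^k\le|z|\le1\bigr\}.
\]
Suppose that $\sigma$ continues radially in $z$ from $|z|=1$ over $R_\rho$. This is trivially true for $\rho=\rho_0$. Every point of $R_\rho$ lies on an annulus
\[
z=cp^k,\qquad\rho_0\le|p|\le|c|^{-1/k},
\]
contained in $R_\rho$. One boundary circle lies over the small ball, and the other lies in $|z|=1$. The monodromy is the $k$-th power of the Serre functor. Proposition \ref{p:max} gives $\|W_a\|\le c_0$ on all of $R_\rho$.

On $R_1$ we have $|z|\ge\rho_0^k$. So by \eqref{e:dZ} and (B1), the radial continuation exists for a fixed distance beyond $R_\rho$ and beyond $|z|=1$. Hence $\rho$ can be increased by a fixed amount, and we reach $\rho=1$. Now let $k\to\infty$. We obtain the continuation for all $|p|<1$ and all $z$, with the bound $c_0$.

For fixed $\tau$, the function $\log\|W_a\|$ is subharmonic and bounded above on the punctured disc. This gives the last assertion.
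\end{proof}

\subsection{Mutations of the components}

\begin{prop}\label{p:prop}
If $X$ is good, then {\rm(G2)} and {\rm(G3)} hold for every generic $\tau\in\U_X$ and every admissible $\varphi$. The decompositions are determined by $\sigma$ and are related by mutations. The gaps between components tend to infinity as $z\to0$ on the ray $\arg z=\varphi$.
\end{prop}

\begin{proof}
Let $a(\tau)$ be a local section of the nilradical. The functions $\tau\mapsto\log\|W_{a(\tau)}\|_{\sigma(\tau,z)}$ are plurisubharmonic by Proposition \ref{p:max}, and locally uniformly bounded above by Proposition \ref{p:hartogs}. If such functions tend to $-\infty$ on an open subset of a connected domain, they do so locally uniformly on the whole domain. The generic locus is connected. So (G2) holds on all of it, locally uniformly.

\emph{Speed of a component.} Let $\A$ be admissible, and suppose that the values of $s(\A)$ converge to the generalized $u$-eigenspace as $z\to0$. Let $\sigma_\A$ have charge $Z|_\A$, and suppose that $\|W|_\A\|_{\sigma_\A}=O(\|W\|_\sigma)$ for all $W$. This holds if $\sigma_\A$ is the restriction of a split $\sigma$. By Lemma \ref{l:glue}(2) it also holds if such a restriction is glued from $\sigma_\A$ and another stability condition.

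Any $a\in H(X)$ is the sum of $\chi_u(a)\cdot1$, a nilpotent element, and an element $a'$ orthogonal to the generalized $u$-eigenspace. On semistable objects $E\in\A$ we have $W_{a'}(E)=o(|s(E)|)=o(|Z(E)|)$. Together with (G2) this gives
\[
\|W_a-\chi_u(a)Z\|_{\sigma_\A}=o(1)\qquad(z\to0).
\]
By \eqref{e:dZ} and $\chi_u(a)=\partial_au$, we conclude that
\begin{equation}\label{e:slow}
e^{u/z}\sigma_\A\ \text{ moves with speed }o(1/|z|)\text{ in $\tau$ and in }\log z .
\end{equation}

\emph{Away from walls.} Assume (G3) at $(\tau,\varphi)$. By \eqref{e:slow}, $e^{u/z}\sigma|_{\A_u}$ stays within $o(1/|z|)$ of its value at one fixed point of the ray. At that point the gluing functors are bounded, by Corollary \ref{c:frames}. So the gap between $\A_u$ and a later $\A_{u'}$ is at least
\[
\pi^{-1}\Im\bigl((u-u')/z\bigr)+o(1/|z|).
\]
Also, $\A_u$ consists exactly of the objects all of whose phases are $-\pi^{-1}\Im(u/z)+o(1/|z|)$. So it is determined by $\sigma$.

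Changing $(\tau,\varphi)$ by $\varepsilon$ moves $\sigma$ by $O(\varepsilon/|z|)$, by (G1) and \eqref{e:dZ}. By Section \ref{s:glue}, the splitting therefore persists on a neighbourhood whose size is proportional to the least of the numbers $|\Im(e^{-i\varphi}(u-u'))|$. Thus (G3) propagates along paths of admissible pairs.

\emph{Crossing a wall.} The eigenvalues have independent differentials. So it remains to treat a short segment from $\tau_-$ to $\tau_+$, with $\varphi$ fixed, on which exactly two of the numbers $\Im(e^{-i\varphi}u)$ cross. Call the two eigenvalues $u$ and $u'$. If the segment is short enough, $\sigma$ stays split along the coarser decomposition in which $\A_u$ and $\A_{u'}$ are merged. We restrict $\sigma$ to $\langle\A_u,\A_{u'}\rangle$. The spaces $s(\A_u)$ and $s(\A_{u'})$ keep their asymptotics on the ray $\varphi$ along the whole segment, because they are the Stokes spaces for a slightly different direction.

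Fix a small $z$ on the ray, and continue the restrictions $\sigma_u,\sigma_{u'}$ to the two components from $\tau_-$. The numbers $\Re(e^{-i\varphi}u)$ and $\Re(e^{-i\varphi}u')$ are distinct. So there is $\varepsilon>0$ such that (b) or (c) holds as long as $e^{u/z}\sigma_u$ and $e^{u'/z}\sigma_{u'}$ have moved by at most $\varepsilon/|z|$. The light component is the one with the larger real part. During this time $\sigma$ is glued, by Lemma \ref{l:glue}(3). Hence \eqref{e:slow} applies, and they have moved only by $o(1/|z|)$. So for small $z$ the continuation reaches $\tau_+$.

At $\tau_+$ the phases of the two components are separated in the opposite order, by an amount proportional to $1/|z|$. Replace the heavy component by the other orthogonal of the light one. The glued filtration is then split along this mutated decomposition with a large gap, and hence so is $\sigma$. The new spaces $s(\A)$ and the new Stokes spaces have the same light member and the same sum, and both pairs are semiorthogonal in the new order. So they coincide.
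\end{proof}

\section{Blow-ups and Products with the Projective Line}\label{s:bl}

\subsection{Notations and preliminaries}
In this section $\dim Y\le4$, and $\pi\colon Y\to X$ is one of the following.
\begin{itemize}
\item The blow-up of a smooth connected $\iota\colon\Sigma\hookrightarrow X$ of codimension two. Let $j\colon D\to Y$ be the exceptional divisor, $p\colon D\to\Sigma$ its projection, and $\Oo(1)=\Oo(-D)$. Put $\kappa=1$.
\item The projection $X\times\PP^1\to X$. Put $\Sigma=X$, $D=Y$ and $\kappa=0$, and let $\Oo(1)$ come from $\PP^1$.
\end{itemize}
Let $\ell\cong\PP^1$ be a fibre of $p$, and put $S_kG=j_*p^*G\otimes\Oo(k)$. Orlov's decompositions \cite{Or} are
\begin{equation}\label{e:orlov}
\Db(Y)=\langle S_{-1}\Db(\Sigma),\ \pi^*\Db(X)\rangle=\langle\pi^*\Db(X),\ S_{1-\kappa}\Db(\Sigma)\rangle .
\end{equation}

Fix $q>0$. Give the Novikov variable of $\ell$ the value $q$ for the blow-up and $q^2$ for the product, and put $\xi=q/z$. The remaining parameters are $\beta=(Q,\tau')$, where $Q$ denotes the Novikov variables of $X$ in a basis of ample classes and $\tau'\in H(Y)$. At $\beta=0$ the operator $\Eu\star$ has two eigenvalues $(u_X,u_\Sigma)$. They are $(0,-q)$ for the blow-up and $(2q,-2q)$ for the product.

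\subsection{The quantum connection}
We use the formal decomposition theorems of Iritani \cite[Theorem 5.18, \S5.8]{IrBl} and Iritani--Koto \cite[Theorem 5.1]{IK}; see also \cite{IrN}. They give an invertible formal change of variables $\tau'\mapsto(\tau_X,\tau_\Sigma)$ and an isomorphism
\[
\Psi(\beta,z)\colon H(Y)\to H(X)\oplus H(\Sigma).
\]
It is a formal power series in $\beta$ and $z$, and it intertwines the quantum connections and the pairings. Its value $\Psi^\circ$ at $\beta=0$ is explicit.

Let $\widehat L_Y$ and $\widehat L_\oplus$ be the fundamental solutions of the two sides in the directions $\beta$, with the logarithms of $Q$ removed, normalized to be the identity at $\beta=0$. Their Taylor coefficients are polynomials in $1/z$, and
\begin{equation}\label{e:birk}
\Psi\,\widehat L_Y=\widehat L_\oplus\,\Psi^\circ .
\end{equation}
By uniqueness of formal Birkhoff factorization, either of $\widehat L_Y$ and $\widehat L_\oplus$ determines the other.

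\begin{prop}\label{p:conn}
Suppose that the quantum cohomology of $\Sigma$ converges. Then that of $Y$ converges if and only if that of $X$ does. In this case the change of variables converges near $\beta=0$, and there are holomorphic isomorphisms $\Psi^\pm(\beta,z)$ with the following properties.
\begin{enumerate}
\item They are defined for $0<|z|\le1$ and $-\delta\le\pm\arg\xi\le\pi+\delta$, for some $\delta>0$. They and their inverses extend continuously to $z=0$. They are $H(X)$-linear at $\beta=0$.
\item $\Psi^-$ takes $s(\pi^*F)$ to $(s(F),0)$ and $s(S_{-1}G)$ to $(0,s(G))$, up to nonzero constants and a twist of $G$ by a fixed line bundle. The same holds for $\Psi^+$ and the second decomposition in \eqref{e:orlov}.
\end{enumerate}
In {\rm(2)}, the Chern characters of $F$ and $G$ may be replaced by arbitrary even classes.
\end{prop}

\begin{proof}
\emph{Step 1: $\beta=0$.} Define $\Psi^\pm_0$ by (2). We claim that, for suitable constants and twists, both are asymptotic to $\Psi^\circ$. For the product, $\Psi^\circ$ is the identity of $H(X)$ tensored with the formal diagonalization for $\PP^1$. The claim is then $\Gamma$-conjecture II for $\PP^1$ \cite{GGI,CDG}.

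For the blow-up, let $\rho_1,\rho_2$ be the Chern roots of the normal bundle $N$. The space $H(Y)$ is spanned by the classes $c=\pi^*a$ and $c=j_*p^*a$. Put $(c_X,c_\Sigma(s))=(a,a|_\Sigma)$ in the first case and $(0,sa)$ in the second.

At $\beta=0$ only multiples of $\ell$ contribute, and $L^{-1}c$ is the hypergeometric series given by the discrete Fourier transform of \cite[\S5.8.1]{IrBl}. Its terms are the residues at $s=\rho_i+k$ of the integrals below. Put
\[
I(s)=c_\Sigma(s)\,\Gamma(s)\Gamma(\rho_1-s)\Gamma(\rho_2-s)\,\xi^s .
\]
For homogeneous $c$, omit a common power of $2\pi$ and of $z$. Omit also the exponential of a class in $H^2(X)$ which accompanies the Chern characters. Then
\begin{align}
(c,s(\pi^*F))&=\int_Xc_X\Gh_X\Ch(F)+\int_\Sigma\Gh_\Sigma\Ch(F)\,\frac1{2\pi i}\int_{\Re s=-1/2}I(s)\,ds,\label{e:mb1}\\
(c,s(S_kG))&=\int_\Sigma\Gh_\Sigma\Ch(G)\,\frac1{2\pi i}\int_{\Re s=-1/2}e^{-2\pi iks}(1-e^{-2\pi is})\,I(s)\,ds.\label{e:mb2}
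\end{align}
To check this, close the contour to the right and push forward from $D=\PP(N)$; the variable $s$ stands for the class of $D$. The second integral is understood by analytic continuation in $\xi$.

Move the contour in \eqref{e:mb1} to the left. For $|\arg\xi|<3\pi/2$ this gives the expansion
\[
\int_X\Gh_X\Ch(F)\Bigl(c_X+\sum_{k\ge1}\frac{(-\xi)^{-k}}{k!}\,\iota_*\Bigl(c_\Sigma(-k)\prod_{\nu=1}^{k-1}(\rho_1+\nu)(\rho_2+\nu)\Bigr)\Bigr).
\]
The bracket is Iritani's formula for the $X$-component of $\Psi^\circ(c)$, multiplied by the inverse fundamental solution of $X$. Here $z$ has been replaced by $-z$, and the classes have been rescaled by the grading.

In \eqref{e:mb2} put $x=e^{-\pi i(2k+1)}\xi$. The integrand becomes
\[
2\pi i\,c_\Sigma(s)\,\frac{\Gamma(\rho_1-s)\Gamma(\rho_2-s)}{\Gamma(1-s)}\,x^s .
\]
This is a confluent hypergeometric integral. For $|\arg x|<3\pi/2$ it is asymptotic to its saddle point expansion, which for $c_\Sigma=1$ starts with a constant times $e^{-x}x^{\rho_1+\rho_2-1}$. This expansion is by definition the continuous Fourier transform which gives the $\Sigma$-component of $\Psi^\circ$. Iritani's branch is $k=0$, and $k=-1$ differs from it by a twist by $\det N$. Since $\Psi^\circ$ preserves the pairings, the claim follows. The formulas also show the $H(X)$-linearity.

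Put $J=\Psi_0^+(\Psi_0^-)^{-1}$ near the two real half-axes. It is a flat automorphism of the direct sum, and it is asymptotic to $1$. So its diagonal blocks are the identity, and $J=1+O(e^{-|\xi|/2})$.

\emph{Step 2: growth.} Suppose that $\widehat L$, one of $\widehat L_Y$ and $\widehat L_\oplus$, converges. For every $\varepsilon>0$ we claim that $\widehat L^{\pm1}=O(e^{\varepsilon/|z|})$, uniformly for $\beta$ sufficiently small.

In the directions other than $Q$ this follows from Gronwall's inequality, because the connection has coefficients $O(1/|z|)$. In the radial direction of $Q$ the equation is logarithmic. Its residue is $z^{-1}$ times the commutator with cup product by a divisor class, and this commutator is nilpotent. So the usual integral equation bounds $\widehat L$ for $|Q|\le|z|^{2n+1}$, where $n=\dim Y$. For larger $|Q|$, conjugate by $|Q|^{\mu/(n+1)}$. The coefficient of $d\log|Q|$ becomes $O(|Q|^{1/(n+1)}/|z|)+O(1)$, and Gronwall's inequality gives the claim.

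\emph{Step 3: a Riemann--Hilbert problem.} Suppose that the quantum cohomology of $X$ converges, and use $(Q,\tau_X,\tau_\Sigma)$ as coordinates. We seek $\widehat L$ holomorphic on $|z|\ge1$ with $\widehat L(\infty)=1$, and $\Psi^\pm$ bounded and holomorphic on the two half-discs, such that
\[
\Psi^\pm\widehat L=\widehat L_\oplus\Psi_0^\pm\ \text{ on }|z|=1,\qquad
\Psi^+(\Psi^-)^{-1}=\widehat L_\oplus J\widehat L_\oplus^{-1}\ \text{ on }[-1,1].
\]
At $\beta=0$ a solution is $(1,\Psi_0^\pm)$. Divide by it. By Step 2 the jumps become uniformly close to the identity for small $\beta$. They are exponentially flat at $z=0$, and analytic and compatible at $z=\pm1$. The small norm theorem \cite[Chapter 8]{FIKN} gives an invertible solution, holomorphic in $\beta$. Its components $\Psi^\pm$ have a common asymptotic expansion at $z=0$.

The formula $\widehat L=(\Psi^\pm)^{-1}\widehat L_\oplus\Psi^\pm_0$ extends $\widehat L$ to $z\ne0$, and shows that its Taylor coefficients in $\beta$ are polynomials in $1/z$. By uniqueness in \eqref{e:birk}, $\widehat L=\widehat L_Y$. The same formula gives (2). The jump relation extends $\Psi^\pm$ to slightly larger sectors, which gives (1).

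If instead the quantum cohomology of $Y$ converges, take $\widehat L_Y$ as given and $\widehat L_\oplus$ as unknown. The jump on $[-1,1]$ is now $(\Psi^-)^{-1}\Psi^+=\widehat L_Y(\Psi_0^-)^{-1}\Psi^+_0\widehat L_Y^{-1}$, and the argument is the same.

\emph{Step 4: convergence.} The coefficient of $1/z$ in a fundamental solution gives the flat coordinates, and its derivatives give the quantum product. So the change of variables and both products converge near $\beta=0$.

On $Y$, a degree is determined by its image in $X$ and by the insertions, since $c_1(Y)\cdot\ell\ne0$. So Cauchy's inequalities bound the individual invariants. On $X$ we have convergence near $Q=0$ and some value of $\tau_X$. The coefficient of $Q^d$ is a polynomial of degree $O(A\cdot d)$ in the components of degree at least $4$. An exponential bound for these polynomials near one point implies such a bound near the origin.
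\end{proof}

\subsection{From large volume to Orlov's decomposition}
Fix a very ample $A$ on $X$, and put $Q^d=e^{-tA\cdot d}$. In this subsection and the next, $o(1)$ refers to $t\to+\infty$ and $\tau'\to0$, with all other data fixed.

\begin{prop}\label{p:cross}
Suppose that the quantum cohomology of $Y$ converges. Let $q$ be small, and then $R$ large. For $t\gg0$ and $\tau'$ small, the large volume stability conditions $\sigma(\tau,z)$, $|z|=1$, continue to the annulus $q\le|\xi|\le R$.

At $\xi=-iR$, respectively $\xi=iR$, the continuation splits along the first, respectively the second, decomposition \eqref{e:orlov}, with gap at least $2$. Its restrictions are large volume stability conditions on $\Sigma$ and $X$. The phase of points on $\Sigma$ minus the phase of points on $X$ is $\pi^{-1}\Im((u_X-u_\Sigma)/z)+O(1)$.

On $|z|=1$ we have $\|W_{\pi^*a}\|=o(1)$ for $a\in H^+(X)$.
\end{prop}

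\begin{proof}
We construct a family starting from Orlov's decomposition, and we identify its other end with large volume.

\emph{Step 1: a model family.} Let $\A=S_{-1}\Db(\Sigma)$ and $\B=\pi^*\Db(X)$. Give $\B$ a large volume stability condition with charge $Z_X$. Put
\[
F_0E=\pi_*E,\qquad F_1E=\pi_*(E(-1)),\qquad Z_i=Z_X\circ F_i .
\]
On $\A$ the functor $F_1[1]$ is $\iota_*$ up to a twist, and $F_0$ vanishes. Let $\sigma_\A$ be the restricted large volume stability condition, for which $F_1[1]$ is exact. For $\log\zeta=\log|\zeta|+i\pi\theta$, consider the pair $(\zeta\sigma_\A,\sigma_\B)$. Write $\Pp_\theta$ for its filtration $\Pp^\A$. Its charge is
\[
Z^\zeta=c_0Z_0+c_1Z_1,\qquad c_0=1+\kappa\zeta,\quad c_1=-\zeta .
\]
Up to a common factor, $c_0$ and $c_1$ are the charges of $\Oo_\ell$ and $\Oo_\ell(-1)[1]$.

For the blow-up $M=\iota^*$, and $\Oo_\Sigma$ has a locally free resolution of length two. For the product $MF=F^{\oplus2}[1]$. By Proposition \ref{p:lv}, condition (a) holds for $\theta\le-1-\kappa+\eta/2$, and (b) holds for $|\zeta|$ small. For $\theta\ll0$ the gap is large. Lemma \ref{l:glue} gives glued stability conditions $\sigma^\zeta$ on the union $V$ of these two regions.

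We claim that $F_1$ is $o(1)$-exact for $\Pp_{-1}$. It is exact on $\A$. The category $\Pp_{-1}(>\phi)$ is generated under extensions by objects of $\A$ and objects $\pi^*F$. The category $\Pp_{-1}(\le\phi)$ is generated by objects of $\A$ and objects $\pi^!F$. For the blow-up, $F_1\pi^*F=F$ and $F_1\pi^!F=F\otimes I_\Sigma^\vee$, where the derived dual $I_\Sigma^\vee$ is a complex of bundles in degrees $\ge0$. For the product these two objects are $0$ and $F^{\oplus2}$. The claim follows from Proposition \ref{p:lv}(1). Also $F_0$ is exact by definition, and $F_0\oplus F_1$ kills no nonzero object.

Take $\zeta$ small with $\theta=-1$, so that $c_0,c_1>0$. By Lemma \ref{l:improve}, $\sigma^\zeta$ is $o(1)$-close to $\Pp_{-1}$. So for any fixed $|\alpha|<\pi/2$ its semistable objects satisfy
\begin{equation}\label{e:Q}
\Re\bigl(e^{i\alpha}Z_1\overline{Z_0}\bigr)\ge0 .
\end{equation}
If $|\alpha-\arg(c_1/c_0)|<\pi/2$, this form is negative on $\ker(c_0Z_0+c_1Z_1)$, except on $Z_0=Z_1=0$. Add an arbitrarily small multiple of a support form of $\sigma^\zeta$ and apply (B3). The family extends, together with \eqref{e:Q}, over any compact part of
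\[
U=\{\,|\arg(c_1/c_0)|<\pi\,\}.
\]
By Lemma \ref{l:improve}, applied along the deformation, the phases differ from those of $\Pp_{-1}$ by amounts between $\arg c_0/\pi$ and $\arg c_1/\pi$, up to $o(1)$.

In terms of $\zeta$, the region $U$ is $-2<\theta<0$, with the ray $\theta=-1$, $|\zeta|\ge1$ removed in the blow-up case. The intersection $U\cap V$ is connected, so the two families agree on it. By \eqref{e:Q} and Lemma \ref{l:glue}, $\|Z_0\|$ and $\|Z_1\|$ are bounded on compact parts of $U\cup V$, uniformly in $t$.

Call a form $\int_Y\gamma\,e^{tA}\Ch$ \emph{negligible} if $\gamma$ is bounded and $\gamma|_\ell=o(1)$. Its restrictions to $\A$ and $\B$ have norm $o(1)$, by Proposition \ref{p:lv}(2). So its norm is $o(1)$ at a point of $V$, and hence on every compact part of $U\cup V$. We enlarge the model family by allowing scalar multiples and small deformations by negligible forms. Then a charge $\int_Y\gamma\,e^{tA}\Ch$ with $\gamma$ bounded is located in the family by its values on $\Oo_\ell$ and $\Oo_\ell(-1)$.

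\emph{Step 2: twisting.} Define $b$ by $Z(\Oo_\ell(k))=\mathrm{const}\cdot(b+2\pi ik)$. The half-plane $\Re b>0$ is the part $0<\arg(c_1/c_0)<\pi$ of $U$.

The functor $E\mapsto\pi_*(E(1))$ is $o(1)$-exact for $\Pp_0$. This is checked as in Step 1. For the blow-up it sends $\pi^*F$ to $F\otimes I_\Sigma$ and $\pi^!F$ to $F$. For the product it sends them to $F^{\oplus2}$ and $0$. Hence $\Pp_0\otimes\Oo(1)$ is $o(1)$-close to $\Pp_{-1}$, since $F_0\oplus F_1$ is nearly exact for both.

Let $\theta=0$ and $\zeta$ be small. Then $\sigma^\zeta\otimes\Oo(1)$ is close to $\Pp_{-1}$, and its charge has $c_0,c_1>0$ up to a negligible form. By (B2) it belongs to the model family over $U$. By continuation, the family over $\Re b>0$ is preserved by $\Oo(1)$, which translates $b$ by $\pm2\pi i$. Tensoring with $A$ moves the family by $o(1)$, by construction.

Take $b$ real and large. A single $\alpha$ in \eqref{e:Q} serves for the whole disc $|b'-b|\le b/2$. So the charge of an object which is semistable at one point of this disc does not vanish anywhere on the disc. The charge is affine in $b'$. Hence $\|\partial_bZ\|=O(1/b)$ near the centre, and $\Oo(1)$ moves the family by $O(1/b)+o(1)$. As in Proposition \ref{p:lv}, tensoring with a fixed vector bundle on $Y$ is therefore $(O(1/b)+o(1))$-exact.

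\emph{Step 3: for large $b$ the model family is at large volume.} Let $H=A^{\otimes m}\otimes\Oo(1)$ be very ample on $Y$. Use it to define $\widetilde Y\subset Y\times C^r$ and $\Phi$ as in Lemma \ref{l:graph}.

Repeat Steps 1 and 2 for $Y\times C^r\to X\times C^r$, starting from $\sigma_{t,\gamma}\boxtimes\sigma_{b'}$. All estimates are uniform in $b'$. We obtain stability conditions $\widetilde\sigma(b,b')$ with charges $\int\gamma\,e^{tA+bH+b'h}\Ch$, for any fixed $\gamma\in1+H^+(Y)$. Let $\sigma(b)$ be the corresponding member of the model family on $Y$. The functors $-\boxtimes\Oo(kh)$ from $\sigma(b)$ to $\widetilde\sigma(b,b')$ are exact up to $\phi_k$. Indeed, this holds where the families split, and it persists by Lemma \ref{l:ell}(2).

There is $b_0$ such that $\widetilde\sigma(b,b')$ restricts to $\widetilde Y$ whenever $b,b'\ge b_0$ and $t$ is large. This follows from Beilinson's resolution, Step 2 and Lemma \ref{l:ell}(3). The variety $\widetilde Y$ also embeds in $X\times C^r$, and $\sigma_{t,1}\boxtimes\sigma_{b+b'}$ restricts to it. The Todd classes of the two normal bundles come from $Y$. So we can choose $\gamma$ such that the two restrictions have the same charge.

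Fix $b$ and let $b'\gg b$. Let $G$ be semistable of phase $\phi$ for the second restriction. Then $F_0G$ and $F_1G$ have phases close to $\phi$ for $\sigma_{t,1}\boxtimes\sigma_{b'}$. So the $\Pp_{-1}$-phases of $G$ are close to $\phi$. By Step 1 its $\widetilde\sigma(b,b')$-phases differ from $\phi$ by less than $2/3$. By (B2), the two restrictions are equal. By continuation they are equal for all $b'\ge b_0$.

Now take $b'=b_0$. The equality says that $\Phi$ is exact from a large volume stability condition on $Y$, with frame $(\pi^*A,H)$ and parameters $(t,b+b_0)$, to $\widetilde\sigma(b,b_0)$. By Lemma \ref{l:graph} and Step 2, $\Phi$ is nearly exact from $\sigma(b)$ to $\widetilde\sigma(b,b_0)$, when first $b$ and then $t$ are large. So these two stability conditions on $Y$ are close. By (B2), $\sigma(b)$ is a large volume stability condition.

\emph{Step 4: the quantum path stays in the model family.} On $|z|=1$ the real part of $b$ tends to infinity as $q\to0$. Choose $q$ so small that Step 3 applies there. On the annulus, $Z_{\tau,z}$ differs from its value at $\beta=0$ by a negligible form. So it remains to follow $\zeta$ at $\beta=0$. Let $-\pi\le\arg\xi\le0$.

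For the product, $\zeta=K_0(2e^{\pi i}\xi)/K_0(2\xi)$, where
\[
K_0(w)=e^{-w}\int_0^\infty e^{-s}s^{-1/2}(s+2w)^{-1/2}\,ds .
\]
The integral shows that $K_0(w)\ne0$ for $|\arg w|\le\pi$, and that $\arg K_0(w)$ has the opposite sign to $\arg w$. Hence $\theta<0$, and the path lies in $U\cup V$. Also $\pi\theta=4\Im\xi+O(1)$.

For the blow-up, \eqref{e:mb2} gives $\zeta=E_1(x)/2\pi i$, where $x=e^{\pi i}\xi$ lies in the closed upper half-plane and
\[
E_1(x)=\int_x^\infty\frac{e^{-s}}s\,ds=e^{-x}\int_0^\infty\frac{e^{-s}}{s+x}\,ds .
\]
So $E_1\ne0$ and $-\Im x-\pi\le\arg E_1\le-\Im x$. Hence $\theta\le-1/2$ and $\pi\theta=\Im\xi+O(1)$. We must still avoid the removed ray, on which $\arg E_1=-\pi/2$.

The locus $\arg E_1=-\pi/2$ lies in the strip $\Im x\le\pi/2$. Since $E_1'\ne0$, it consists of curves along which $|E_1|$ is strictly monotone. Follow such a curve in the direction of increasing $|E_1|$. It cannot approach $x=0$, the positive axis, or $\Re x=-\infty$, where the argument has other values. It cannot approach $\Re x=+\infty$, where $E_1\to0$. So it ends on the negative axis, where $\Im E_1=-\pi$. Thus $|\zeta|\le1/2$ on this locus, and the path lies in $U\cup V$.

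In both cases $\theta\ll0$ at $\xi=-iR$, which gives the splitting and the formula for the phases.

For the product, the half $0\le\arg\xi\le\pi$ is the twist of this picture by $\Oo(1)$. For the blow-up it is the dual picture. There one uses the light subcategory $S_0\Db(\Sigma)$, the filtrations $\Pp_\theta\otimes\Oo(1)$, and the function $1+\zeta=E_1(e^{-\pi i}\xi)/2\pi i$. These filtrations are the $\Pp^\B$ of the second decomposition \eqref{e:orlov}, and (a) holds for $\theta\ge1-\eta/2$. Step 2 attaches the resulting region to $U$.

Finally, $W_{\pi^*a}$ is negligible for $a\in H^+(X)$, because $L$ is $H(X)$-linear at $\beta=0$.
\end{proof}

\subsection{Invariance of goodness}

\begin{theorem}\label{t:inv}
Suppose that $\Sigma$ is good. Then $Y$ is good if and only if $X$ is good. In this case the components of $Y$ are those of $X$ together with those of $\Sigma$.
\end{theorem}

\begin{proof}
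Convergence is settled by Proposition \ref{p:conn}. Take $q$ as in Proposition \ref{p:cross}. For $t\gg0$ and $\tau'$ small we obtain open sets of large volume points $\tau\in\U_Y$, $\tau_X\in\U_X$ and $\tau_\Sigma\in\U_\Sigma$. Write $\sigma_Y,\sigma_X,\sigma_\Sigma$ for the continuations in $z$. We treat the rays with $-\pi\le\arg\xi\le0$, using $\Psi^-$ and the first decomposition $\langle\A,\B\rangle$ of \eqref{e:orlov}. The other rays are treated in the same way with $\Psi^+$.

\emph{The basic estimate.} Let $\eta_0>0$ be small. Suppose that $\sigma_X$ and $\sigma_\Sigma$ exist on an initial segment of such a ray, and that on this segment
\begin{equation}\label{e:star}
\|W_a\|\le\eta_0\quad\text{for $a$ in fixed bases of $H^+(X)$ and $H^+(\Sigma)$}.
\end{equation}
For $|\xi|\le R$ this holds by Proposition \ref{p:lv}.

By Proposition \ref{p:conn}, $Z|_\B=W_v$ for a bounded class $v\in H(X)$. Its degree zero part $v_0$ has a nonzero limit at $z=0$, by the expansions in Step 1 of that proof. So for $|\xi|\ge R$ the form $Z|_\B$ is the charge of a small deformation $\sigma_\B$ of $v_0\sigma_X$. In the same way we obtain $\sigma_\A$ from $\sigma_\Sigma$.

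By \eqref{e:dZ} and \eqref{e:star}, the conditions $e^{u_X/z}\sigma_\B$ and $e^{u_\Sigma/z}\sigma_\A$ stay within distance
\[
O(\eta_0|\xi|+\log|\xi|)
\]
of their large volume values. The implied constant does not depend on $t$. At large volume the gluing functors are bounded, uniformly in $t$, by Proposition \ref{p:lv}. Now $(u_X-u_\Sigma)/z$ is a positive multiple of $\xi$. Fix $\eta_0$ small and $R$ large. Then for $|\xi|\ge R$ the pair $(\sigma_\A,\sigma_\B)$
\begin{itemize}
\item has gap at least a positive multiple of $|\xi|$, if $\Im\xi\le-|\xi|/2$;
\item satisfies (b), if $\Re\xi\le-|\xi|/2$;
\item satisfies (c), if $\Re\xi\ge|\xi|/2$.
\end{itemize}
At $\xi=-iR$ the condition $\sigma_Y$ is glued from this pair, by Proposition \ref{p:cross}. Move along $|\xi|=R$ and then along the ray. By Lemma \ref{l:glue}(3), $\sigma_Y$ exists and is glued on the whole segment where \eqref{e:star} holds.

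Since $\Sigma$ is good, its half of \eqref{e:star} holds for all $z$ once $t$ is large, by Propositions \ref{p:hartogs} and \ref{p:lv}(2).

\emph{From $X$ to $Y$.} If $X$ is good, then all of \eqref{e:star} holds for all $z$, for the same reason. So $\sigma_Y$ continues to $z\to0$. Lemma \ref{l:glue}(2) and the boundedness of $(\Psi^\pm)^{-1}$ give (G1) for $Y$.

\emph{From $Y$ to $X$.} Suppose that $Y$ is good. By Proposition \ref{p:hartogs}, $\sigma_Y$ exists for all $z$ at our parameters $\tau$. By the same proposition and Proposition \ref{p:cross},
\[
\|W_{\pi^*a}\|_{\sigma_Y}=o(1)\qquad\text{for }a\in H^+(X),\text{ uniformly in }z .
\]
Continue $\sigma_X$ along a ray as long as \eqref{e:star} holds. There $\sigma_Y$ is glued, so $W_{\pi^*a}|_\B$ has norm $o(1)$, by Lemma \ref{l:glue}(2). By the $H(X)$-linearity at $\beta=0$, this form is $W_{av+o(1)}$, uniformly in $z$. The class $v$ has a bounded inverse for the cup product. Therefore $\|W_a\|_{\sigma_X}=o(1)$ for all $a\in H^+(X)$.

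For large $t$ this improves \eqref{e:star} to the bound $\eta_0/2$. So the continuation never stops, and (G1) holds for $X$.

\emph{Conditions {\rm(G2)} and {\rm(G3)}.} In either case $\sigma_Y$ is now glued for all $|\xi|\ge R$. The change of variables identifies the quantum algebra of $Y$ with the product of those of $X$ and $\Sigma$, and $\Psi^\pm|_{z=0}$ is an isomorphism of modules over this algebra. Hence its transpose preserves the nilradicals. By Lemma \ref{l:glue}(2), (G2) holds for $Y$ if and only if it holds for $X$.

Choose a generic $\tau$, and an admissible ray very close to $\arg\xi=-\pi/2$. Then $\Psi^-$ identifies the Stokes spaces of $Y$ with those of $\Sigma$ followed by those of $X$. On this ray $\sigma_Y$ splits along $\langle\A,\B\rangle$. Its restrictions are at bounded distance from $\sigma_\Sigma$ and $\sigma_X$. Splittings whose gaps tend to infinity are not affected by a bounded change. So by Proposition \ref{p:prop}, the decompositions of $\Sigma$ and $X$ combine to give (G3) for $Y$.

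Conversely, let $Y$ be good and let $E\in\A_u$. All phases of $E$ are $-\pi^{-1}\Im(u/z)+o(1/|z|)$ as $z\to0$. The phases of $E_\A$ and $E_\B$ are among them. But by the basic estimate, the phases of fixed nonzero objects of $\A$ and $\B$ separate at a rate proportional to $1/|z|$. So $\A_u$ lies in $\A$ if $u$ is near $u_\Sigma$, and in $\B$ if $u$ is near $u_X$. The components contained in $\B$ give (G3) for $X$.
\end{proof}

\section{Proof of the Main Theorems}\label{s:proof}

\begin{lemma}\label{l:fact}
Birational varieties of dimension at most $4$ are connected by blow-ups and blow-downs along smooth connected centres of codimension two.
\end{lemma}

\begin{proof}
By weak factorization \cite{AKMW}, it suffices to treat the blow-up of $X$ along a smooth connected $\Sigma$ of codimension $r\ge3$. We use induction on $r$.

We have $\dim\Sigma\le4-r<r-1$. So two general sections of a globally generated twist of the conormal bundle are everywhere independent. Hence two general hypersurfaces of large degree through $\Sigma$ meet in a smooth subvariety $S$ of codimension two.

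Let $\widetilde S$ be the strict transform of $S$ in $\Bl_\Sigma X$, and let $\Sigma'$ be the preimage of $\Sigma$ in $\Bl_SX$. Then
\[
\Bl_{\widetilde S}\Bl_\Sigma X\cong\Bl_{\Sigma'}\Bl_SX,
\]
since both are the blow-up of the ideal $I_\Sigma I_S$. The centres $S$ and $\widetilde S$ have codimension two. The centre $\Sigma'$ is a $\PP^1$-bundle over $\Sigma$, and has codimension $r-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} and Corollary \ref{c:rep}]
Points, curves of positive genus and surfaces with nef canonical class are good, by Lemma \ref{l:nef}. By Theorem \ref{t:inv}, goodness is preserved by products with $\PP^1$, and by blowing up and down points on surfaces. So all varieties of dimension at most two are good. Their components are derived categories of varieties with nef canonical class and of no larger dimension.

Let $X$ be birational to $S\times\PP^k$, with $\dim S\le2$ and $n=\dim X\le4$. The variety $S\times(\PP^1)^k$ is good. By Lemma \ref{l:fact} it is connected to $X$ by blow-ups and blow-downs whose centres have dimension $n-2\le2$, and are therefore good. By Theorem \ref{t:inv}, $X$ is good. Each of its components is a component of $S$ or of one of the centres. If $X$ is rational, take $S$ to be a point. This proves (3) and the corollary. Parts (1) and (2) are Propositions \ref{p:hartogs} and \ref{p:prop}.
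\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Take $\tau$ generic and $\varphi$ admissible. By semisimplicity every $H_u$ is a line. Since $\dim H_u=\dim H(X_u)$, every $X_u$ is a point. So $\A_u$ is generated by an exceptional object $E_u$, and $(E_u)$ is a full exceptional collection. The sections $s(E_u)$ and $y_u$ both span $H_u$, and both have self-pairing $1$. Hence $y_u=\pm s(E_u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Semisimplicity gives a full exceptional collection, by Theorem \ref{t:A}. A full exceptional collection forces the odd cohomology to vanish, by additivity of Hochschild homology.

Finally, suppose that $b_3(X)=0$. Then all odd cohomology of the rational threefold $X$ vanishes. By the same additivity, no $X_u$ is a curve of positive genus. So all $X_u$ are points, and $\Eu\star_\tau$ has simple spectrum at generic $\tau$. Hence the quantum cohomology is semisimple.
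\end{proof}

\end{document}
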